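\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amsfonts,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\sfs}{{\mathsf s}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\finishproof}{\hfill$\Box$\medskip}

\begin{document}
\title{On the Spectral Rigidity of Ellipsoids without Symmetry}
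\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent An ellipsoid with distinct semi-axes in $\R^n$, $n\ge3$, is shown to be spectrally rigid among all smooth domains. A continuous deformation preserving the Dirichlet, Neumann or Robin spectrum, or the lengths of the periodic billiard trajectories, consists of congruent ellipsoids. No symmetry is imposed. We extend the Radon transform over Liouville tori to the resonant Fourier modes, and prove that the kernel of the extended transform is the space of infinitesimal rigid motions. We also prove that the frequency map of the tori involved has a definite differential.
\end{abstract}

\section{Introduction}

The subject of this paper is the spectral rigidity of ellipsoids and the integral geometry that governs it. Throughout, $n=d+1\ge3$ and
\[
E=\{x\in\R^n:\ A^{-1}x\cdot x\le1\},\qquad A={\rm diag}(a_0,\dots,a_d),\qquad a_0>\dots>a_d>0 .
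\]
Put $\Gamma=\p E$. A {\em deformation} of $E$ is a family of compact smooth domains $\Omega_t$, $0\le t\le1$, with $\Omega_0=E$, whose boundaries are images of embeddings of $\Gamma$ depending continuously on $t$ in the $C^\infty$ topology. It is {\em trivial} if every $\Omega_t$ is congruent to $E$.

Let $\Delta_t$ be the positive Laplacian in $\Omega_t$, either with the Dirichlet condition for all $t$, or with a Robin condition $\p_\nu u=K_tu$. Here $\nu$ is the outer normal and $K_t$ is real and continuous in $t$ with values in $C^\infty$. The Neumann condition is the case $K_t=0$.

\medskip
\noindent{\large\bf Problem A.} Suppose that the spectrum of $\Delta_t$ does not depend on $t$. Is the deformation trivial?
\medskip

Much is known in the plane. Hezari and Zelditch proved infinitesimal rigidity of ellipses under symmetric deformations \cite{HZ1}, and later that ellipses of small eccentricity are determined by their spectrum \cite{HZ2}. Koval \cite{Kov} obtained local spectral uniqueness for almost every ellipse. The last two results rest on the local Birkhoff conjecture for planar tables (see \cite{ADK,KS}). Symmetric tables near an ellipse are treated in \cite{FKS}.

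For $n=3$, Popov and Topalov \cite{PT1} introduced the Radon transform which assigns to a function on $\Gamma$ its means over the Liouville tori of the billiard. They proved that it is injective on functions invariant under the reflections in the coordinate planes, and that the frequency map is non-degenerate. From this they deduced the rigidity of symmetric Robin functions on a fixed table. In \cite{PT2} they obtained infinitesimal rigidity of the table itself under symmetric deformations, in dimensions two and three.

The symmetry is essential to that approach. A variation of $\Gamma$ which is odd in one coordinate has zero Radon transform, and it moves no simple eigenvalue to first order. We know of no published answer to Problem A for any ellipsoid with distinct semi-axes in dimension $n\ge3$.

We solve Problem A under a weaker hypothesis than isospectrality:
\begin{itemize}
\item[(H)] {\em There is $N$ such that, for all large $\xi$, the interval $[\xi,2\xi]$ contains a point at distance at least $\xi^{-N}$ from $\bigcup_t{\rm Spec}\,\Delta_t$.}
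\end{itemize}
An isospectral deformation satisfies (H) by Weyl's law. So does one that is weakly isospectral in the sense of \cite{PT1}.

\begin{Th}\label{Th:Laplace}
Every deformation of $E$ satisfying {\rm(H)} is trivial. In particular, every isospectral deformation of $E$ is trivial.
\end{Th}

Let ${\mathcal L}_t$ be the set of lengths of the periodic billiard trajectories in $\Omega_t$. By Sard's theorem ${\mathcal L}_0$ has measure zero.

\begin{Th}\label{Th:length}
If $\bigcup_t{\mathcal L}_t$ has empty interior, in particular if ${\mathcal L}_t$ does not depend on $t$, then the deformation is trivial.
\end{Th}

Neither theorem assumes symmetry, convexity, analyticity, or differentiability in $t$. They do not assert that $E$ is determined by its spectrum, and they do not cover ellipsoids with two equal semi-axes.

To reach the variations which the Radon transform does not see, we enlarge the transform. We use the Liouville tori $\Lambda_\ka$ whose chords touch the confocal quadrics with parameters
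\begin{equation}\label{e:kappa}
\la:=\ka_1\in(0,a_d),\qquad \ka_i\in(a_i,a_{i-1}),\quad 2\le i\le d .
\end{equation}
In angle variables the billiard map acts on $\Lambda_\ka$ by $\te\mapsto\te+\om(\ka)$. For a function $g$ on $\Gamma$ put
\[
\cR_kg(\ka)=(2\pi)^{-d}\int_{\Lambda_\ka}g\,e^{-\ii k\cdot\te}\,d\te,\qquad k\in\Z^d .
\]
The transform of \cite{PT1} is $\cR_0$. Call the pair $(k,\ka)$ {\em resonant} if $k\cdot\om(\ka)\in2\pi\Z$.

\medskip
\noindent{\large\bf Problem B.} Which functions $g$ satisfy $\cR_kg(\ka)=0$ for all resonant pairs?
\medskip

Let $\cN$ be the span of the functions $x_l/|A^{-1}x|^2$ and $x_lx_m/|A^{-1}x|^2$, $l\ne m$. These are the normal velocities of the rigid motions, divided by $|A^{-1}x|$. Fix $\la_0\in(0,a_d]$ and $\ka_i^*\in(a_i,a_{i-1})$, $i\ge2$. Let $\cP$ be the set of parameters \eqref{e:kappa} with $\la<\la_0$ and $\ka_i\le\ka_i^*$. Let $D\subset\Gamma$ be the closed band covered by the corresponding tori.

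\begin{Th}\label{Th:Radon}
A function $g\in C(D,\R)$ satisfies $\cR_kg(\ka)=0$ for all resonant pairs with $\ka\in\cP$ if and only if $g\in\cN$.
\end{Th}

The plan of the proofs comes from \cite{PT1}. One integrates over Liouville tori, treats the integrals as analytic functions of the caustic parameter $\la$, and uses the frequency map to obtain a dense supply of suitable tori.

Two further facts make this plan work without symmetry. First, as $\la\to0$ the frequencies behave like $\sqrt\la$, whereas the angle variables are analytic in $\la$. Hence $\cR_kg$ has too many zeros. This gives an elliptic estimate for $g$, and then its analytic continuation to the complex domain. Second, the frequency map of the tori \eqref{e:kappa} has a {\em definite} differential (Proposition \ref{Prop:convex}). Hence the resonant modes enter the second variation of the quasi-eigenvalues with one sign and cannot cancel.

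Several ingredients have precedents. The resonant Fourier coefficients are Poincar\'e's obstruction to the persistence of resonant tori. Complex singularities of elliptic functions were used for planar billiards in \cite{DR,KS}, and our use of interpolation inequalities is in the spirit of \cite{ADK}. That integrability near the boundary forces analyticity is the subject of \cite{OA} for planar tables; we do not use that work. Playing quasi-modes against spectral gaps is an idea of Popov and Topalov \cite{PT2}. Our monodromy operator is a form of the inside--outside duality \cite{EP}, and its phase is the generating function of \cite{Bialy}. Injectivity of the frequency map was proved in \cite{DrR}; here we need its sign.

Sect.~\ref{sec:tori} describes the tori. Theorem \ref{Th:Radon} is proved in Sect.~\ref{sec:rigidity}, and the frequency map is studied in Sect.~\ref{sec:frequencies}. Sect.~\ref{sec:proofs} contains the proofs of Theorems \ref{Th:Laplace} and \ref{Th:length}. The monodromy operator is constructed in the Appendix.

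\section{Liouville tori, action-angle variables, and Radon transform}\label{sec:tori}

\subsection{Parameterization of the tori}

The elliptic coordinates of $x\in\Gamma$ are the non-zero roots $\mu_i\in[a_i,a_{i-1}]$, $1\le i\le d$, of $\sum x_l^2/(a_l-s)=1$. One has $x_l^2=a_l\prod_i(a_l-\mu_i)/\prod_{m\ne l}(a_l-a_m)$. Write
\[
\mu_1=a_1+(a_0-a_1)\sin^2\phi,\qquad \mu_i=a_i+y_i^2\quad(i\ge2),
\]
with signs such that $x_0,x_1,x_i$ are positive multiples of $\cos\phi,\sin\phi,y_i$. Then $(\phi,y)$ are analytic coordinates on the open dense set $\{\mu_i<a_{i-1},\ i\ge2\}$.

On the ellipse $y=0$ we have $x_0=\sqrt{a_0}\cos\phi$, $x_1=\sqrt{a_1}\sin\phi$ and $|A^{-1}x|^2=\mu_1/(a_0a_1)$. Near it,
\begin{equation}\label{e:xy}
x_i=c_i\sqrt{\mu_1-a_i}\;y_i\,(1+O(|y|^2)),\qquad c_i>0,\quad i\ge2 .
\end{equation}

We identify an oriented line crossing $E$ with its point of entry $x$ and its direction $v$. By Jacobi's separation of variables (see \cite{KT}), the eikonal equation has the complete integral
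\[
\frac12\sum_{i=0}^d\int^{\mu_i}\!\sqrt{R(s)}\,ds,\qquad R(s)=\frac{\prod_{j=1}^d(\ka_j-s)}{\prod_{l=0}^d(a_l-s)} ,
\]
where $\mu_0$ is the elliptic coordinate vanishing on $\Gamma$. Along a chord, $\mu_0$ runs from $0$ to $\la$ and back. The other $\mu_i$ oscillate in the disjoint {\em bands} $\fb_1=[a_1,a_0]$ and $\fb_i=[a_i,\ka_i]$, $i\ge2$.

The torus $\Lambda_\ka$ is parameterized by $\varphi\in\T^d=(\R/2\pi\Z)^d$, where
\[
\phi=\varphi_1,\qquad y_i=r_i\sin\varphi_i,\qquad r_i=\sqrt{\ka_i-a_i},
\]
and every $\varphi_i$ increases along the chords. Thus $D$ is the product of a circle and a closed box in the coordinates $(\phi,y)$. As $\ka_i^*\to a_{i-1}$, the bands $D$ exhaust a dense subset of $\Gamma$. The Joachimsthal integral $J=|A^{-1}x\cdot v|$ is a positive constant on each torus.

\subsection{Action-angle variables}

The actions and the frequency vector are
\[
I_i=\frac1\pi\int_{\fb_i}\!\sqrt R\,ds,\qquad \om=-\frac{\p S}{\p I},\qquad\mbox{where}\quad S=\int_0^\la\!\sqrt R\,ds .
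\]
A linear combination of the $2\p_{\ka_j}\sqrt R$ has the form $f\sqrt R$, with $f=p(s)/\prod_j(\ka_j-s)$ and $\deg p\le d-1$. A non-zero $p$ cannot change sign in all $d$ bands, so $\p I/\p\ka$ is invertible.

For $k\in\Z^d$ let $f_k=p_k/\prod_j(\ka_j-s)$ be determined by $\int_{\fb_i}f_k\sqrt R\,ds=2\pi k_i$. Differentiating the complete integral in $I$ gives
\begin{equation}\label{e:angles}
k\cdot\te=\sum_{i=1}^d\int_0^{\varphi_i}p_k(\mu_i)\,w_i\,d\varphi_i,\qquad
k\cdot\om=-\frac12\int_0^\la f_k\sqrt R\,ds ,
\end{equation}
where
\[
w_i=\frac{\sqrt{R(\mu_i)}\,|d\mu_i/d\varphi_i|}{4\prod_j(\ka_j-\mu_i)} .
\]
Each $w_i$ is a nowhere vanishing analytic function of $\mu_i\in\fb_i$, and it remains so as $r_2,\dots,r_d\to0$. It depends on $\la$ only through a factor $(\mu_i-\la)^{-1/2}$.

\begin{Lemma}\label{Lem:lambda}
Fix $\ka_2,\dots,\ka_d$ and write $\te=\Theta_\la(\varphi)$.
\begin{itemize}
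\item[(a)] $\Theta_\la$ is holomorphic in $\la$ near $0$. For real $\la$, including $\la=0$, it is an analytic diffeomorphism of $\T^d$.
\item[(b)] $\om=\sqrt\la\,\varpi(\la)$ with $\varpi$ holomorphic near $0$.
\item[(c)] The pull-back of $\varpi(0)\cdot\p_\te$ by $\Theta_0$ is $X=\sum X_i\p_{\varphi_i}$, where the $X_i$ are nowhere vanishing functions of $\mu_1,\dots,\mu_d$.
\end{itemize}
\end{Lemma}
{\em Proof.} Holomorphy is clear from \eqref{e:angles}. The Jacobian of $\Theta_\la$ is a non-zero multiple of $\prod_{i<j}(\mu_i-\mu_j)\prod_iw_i$, and $\Theta_\la$ acts trivially on homology. This gives (a).

The substitution $s=\la(1-u^2)$ gives (b), with $k\cdot\varpi(0)=-c\,p_k(0)$ for some $c>0$. Hence $\sum X_iw_i\,p(\mu_i)=-c\,p(0)$ whenever $\deg p\le d-1$. By Lagrange interpolation, $X_iw_i=-c\prod_{j\ne i}\mu_j/(\mu_j-\mu_i)\ne0$. \finishproof

Let $b+Cx$ be an infinitesimal rigid motion and $g=A^{-1}x\cdot(b+Cx)/|A^{-1}x|^2$. Since the $a_l$ are distinct, this identifies the Lie algebra of motions with $\cN$. If $v$ is reflected into $v'$ at $x$, then $2Jg=(v-v')\cdot(b+Cx)$. As $v\cdot(b+Cx)$ is constant along a line, $g$ is a coboundary on each torus. This proves the ``if'' part of Theorem \ref{Th:Radon}.

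\section{$\cR$-rigidity}\label{sec:rigidity}

\subsection{An elliptic estimate and analyticity}

In this subsection $\ka_i=\ka_i^*$ for $i\ge2$, so only $\la$ varies. Let $\tilde g(\varphi)$ be the pull-back of $g$ to $\T^d$. It does not depend on $\la$, and it is invariant under the reflections $\varphi_i\mapsto\pi-\varphi_i$, $i\ge2$. By Lemma \ref{Lem:lambda}(c), these reflections carry $X$ to the fields
\begin{equation}\label{e:fields}
X_1\p_{\varphi_1}\pm X_2\p_{\varphi_2}\pm\dots\pm X_d\p_{\varphi_d},
\end{equation}
which span the tangent space everywhere. Let $\|\cdot\|_s$ be the Sobolev norm on $\T^d$, and fix an integer $s>d/2$.

\begin{Prop}\label{Prop:estimate}
There are $r\in(0,\la_0/2)$ and $C$ such that every smooth $g$ satisfies
\[
\|\tilde g\|_s^2\le C\|g\|_{C(D)}^2+C\sum_k|k|^{2s}m_k(g)^2 .
\]
Here $m_k(g)$ is the supremum of $|\cR_kg(\la)|$ over the resonant $\la\in[r,2r]$, and $m_k(g)=0$ if there is none.
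\end{Prop}
{\em Proof.} By the invariance of $\tilde g$, each field \eqref{e:fields} applied to $\tilde g$ has the same norm as $X\tilde g$. So $\|\tilde g\|_s\le C(\|X\tilde g\|_{s-1}+\|\tilde g\|_0)$. The pull-back of $\varpi(0)\cdot\p_\te$ by $\Theta_\la$ is $X+O(\la)$. Hence, for small $\la$,
\begin{equation}\label{e:elliptic}
\|\tilde g\|_s^2\le C\sum_k|k\cdot\varpi(0)|^2|k|^{2s-2}|\cR_kg(\la)|^2+C\|\tilde g\|_0^2 .
\end{equation}
Fix $c_0>0$ so small that the terms outside the cone
\begin{equation}\label{e:cone}
|k\cdot\varpi(0)|\ge c_0|k|
\end{equation}
are absorbed by the left side.

In the cone, $|\p_\la(k\cdot\om)|\ge c_0|k|/(4\sqrt r)$ on $[r,2r]$ if $r$ is small. For large $|k|$ we can therefore split $[r,2r]$ into intervals of length at most $C\sqrt r/(c_0|k|)$, each containing a resonant value. Poincar\'e's inequality gives
\[
\int_r^{2r}|\cR_kg|^2d\la\le2r\,m_k(g)^2+\frac{Cr}{c_0^2|k|^2}\int_r^{2r}|\p_\la\cR_kg|^2d\la .
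\]
Moreover,
\[
\sum_k|k|^{2s-2}|\p_\la\cR_kg|^2\le\|\p_\la(\tilde g\circ\Theta_\la^{-1})\|_{s-1}^2\le C\|\tilde g\|_s^2 .
\]
Average \eqref{e:elliptic} over $[r,2r]$. The derivative terms contribute $Crc_0^{-2}\|\tilde g\|_s^2$, which is absorbed when $r$ is small. The finitely many remaining $k$ contribute $C\|g\|^2_{C(D)}$. \finishproof

We shall use twice the following consequence of Jensen's formula:
\begin{equation}\label{e:Jensen}
|F(0)|\le2^{-N}\max_{|\la|\le r}|F|\quad\mbox{if $F$ is holomorphic and has $N$ zeros in }|\la|\le r/2 .
\end{equation}

\begin{Prop}\label{Prop:analytic}
If $g\in C(D)$ and all its resonant coefficients with $\ka\in\cP$ vanish, then $g$ is real-analytic in the interior of $D$.
\end{Prop}
{\em Proof.} Write $\cR_kg(\la)$ as an integral in $\varphi$. It is then holomorphic in $|\la|\le r$ and bounded there by $Ce^{Cr|k|}$.

Let $c_0>0$ be arbitrary. For large $k$ in the cone \eqref{e:cone}, Lemma \ref{Lem:lambda}(b) gives at least $c\,c_0\sqrt r\,|k|$ zeros in $(0,r/2]$. Take $r$ so small that $\sqrt r$ dominates $r$. Then \eqref{e:Jensen} shows that $\cR_kg(0)$ decays exponentially in the cone.

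The analytic wave front set $WF_A$ of a tempered distribution lies in the asymptotic cone of the support of its Fourier transform, and $WF_A$ is invariant under analytic diffeomorphisms \cite[Sect.~8.4, 8.5]{Hor}. Hence every covector in $WF_A(\tilde g)$ annihilates $X$. By symmetry it annihilates all the fields \eqref{e:fields}. So $WF_A(\tilde g)$ is empty. Over the interior of $D$ the map $\varphi\mapsto(\phi,y)$ is a local diffeomorphism. \finishproof

\subsection{The kernel of the transform}

The main step concerns the first non-zero Taylor term of $g$ along the ellipse $y=0$.

\begin{Lemma}\label{Lem:jet}
Let $g$ be as in Proposition \ref{Prop:analytic}, and suppose that
\[
g=\sum_{|\alpha|=m}g_\alpha(\phi)\,x_2^{\alpha_2}\cdots x_d^{\alpha_d}+O(|y|^{m+1}).
\]
Then each $\mu_1g_\alpha$ is a trigonometric polynomial of degree at most $2-m$. In particular, $g_\alpha=0$ if $m\ge3$.
\end{Lemma}

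\noindent{\em Proof of Theorem \ref{Th:Radon}.} We may subtract elements of $\cN$ from $g$. We apply Lemma \ref{Lem:jet} successively for $m=0,1,2,\dots$

For $m=0$, subtracting the elements with numerators $x_0,x_1,x_0x_1$ leaves $g_0=C_1+C_2/\mu_1$. Letting $r_i\to0$ in $\cR_0g=0$ gives $\int g_0(\mu_1-\la)^{-1/2}d\phi=0$ for all small $\la$. So $g_0$ is orthogonal to $\mu_1^{-1/2}$ and $\mu_1^{-3/2}$. Hence $\int g_0^2\mu_1^{-1/2}d\phi=0$, and $g_0=0$.

For $m=1$, the numerators $x_i$, $x_0x_i$, $x_1x_i$, $i\ge2$, remove the whole term.

For $m=2$, the numerators $x_ix_j$, $i\ne j$, leave $\sum_{i\ge2}C_ix_i^2/\mu_1$. The quadratic part of $\cR_0g$ in $(r_2,\dots,r_d)$ is then a sum of positive multiples of $C_ir_i^2$. So all $C_i$ vanish.

For $m\ge3$ there is nothing to remove. Thus $g$ minus an element of $\cN$ vanishes to infinite order along $y=0$. By Proposition \ref{Prop:analytic} it is zero. \finishproof

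\noindent{\em Proof of Lemma \ref{Lem:jet}.} Fix $\alpha$ and write $\mu=\mu_1$.

\medskip
\noindent{\sc Step 1: passage to the ellipse.} Put
\[
P(s)=(\la-s)(a_0-s)(a_1-s),\qquad
\vt=c\int_0^\phi\frac{d\phi}{\sqrt{\mu-\la}},\qquad
\delta=c\int_0^\la\frac{ds}{\sqrt P},
\]
where $c=c(\la)$ makes $\vt=2\pi$ at $\phi=2\pi$. Note that $c'<0$. Decrease $\la_0$ so that $\delta'>0$ and $\delta<\pi/2$ on $(0,\la_0)$. For either choice of sign set
\[
Y(s)=\pm\frac1c\sum_{i\ge2}\frac{\alpha_i\sqrt{-P(a_i)}}{s-a_i},\qquad
\rho=\frac1{2\pi}\int_0^{2\pi}\!Y(\mu)\,d\vt,\qquad
\sigma=c\int_0^\la\frac{Y\,ds}{\sqrt P}.
\]

Take $k=(l,\pm\alpha)$ and let $r_2=\dots=r_d=r\to0$. Away from the shrinking bands, $R\to(\la-s)^2/P$. The condition on $\fb_i$, $i\ge2$, forces the coefficient of $1/(\ka_i-s)$ in $f_k$ to tend to $2k_i\sqrt{-P(a_i)}/(a_i-\la)$. Together with the condition on $\fb_1$, this gives $\frac12(s-\la)f_k\to c\,(l+\rho-Y(s))$. By \eqref{e:angles},
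\[
k\cdot\te\to(l+\rho)\vt-\int_0^\vt Y\,d\vt+\sum_{i\ge2}k_i\varphi_i,\qquad
k\cdot\om\to2\zeta_l:=(l+\rho)\delta-\sigma ,
\]
and $d\te\to d\vt\,d\varphi_2\cdots d\varphi_d$. Define
\[
W=\prod_{i\ge2}(\mu-a_i)^{\alpha_i/2}\exp\Big(\ii\int_0^\vt Y\,d\vt\Big),\qquad
\Phi=g_\alpha W=\sum_{l\in\Z}\Phi_l(\la)\,e^{\ii(l+\rho)\vt}.
\]

Among the products $\prod\sin^{\alpha_i'}\varphi_i$ with $|\alpha'|=m$, only $\alpha'=\alpha$ contains the harmonic $\pm\alpha$. So by \eqref{e:xy}, $r^{-m}\cR_kg$ tends to a non-zero multiple of $\Phi_l$. On a compact subinterval of $(0,\la_0)$ we have $\zeta_l'\ne0$ for large $|l|$. The zeros of $\sin\zeta_l$ there are therefore limits of resonant values. Hence, on any such interval and for large $|l|$,
\begin{equation}\label{e:zeros}
\sin\zeta_l(\la)=0\quad\Longrightarrow\quad\Phi_l(\la)=0 .
\end{equation}

We need some standard facts. The function $e^{\ii\phi}$ is elliptic in $\vt$. The function $\mu$ is even and elliptic of order two, with periods $\pi$ and $2\ii\tau(\la)$, and $c^2\mu_\vt^2=4P(\mu)$. For real $\la\ge0$:
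\begin{itemize}
\item $\phi$ maps the strip $|\Im\vt|<\tau$ conformally onto $\{\mu\notin(-\infty,\la]\}$;
\item $\phi$ is even about $\vt=\ii\tau$;
\item $\mu(\ii\tau+s)$ decreases from $\la$ to $-\infty$ on $0\le s\le\pi/2$, and vanishes at $s=\delta/2$.
\end{itemize}
The logarithmic derivative of $W$ has residues $\alpha_i$ and $0$ at the two points of a period cell where $\mu=a_i$, and residue $-m$ at the pole of $\mu$. So $W$ is meromorphic in $\vt$. It has poles of order $m$ at the poles of $\mu$, and it vanishes only where $\mu=a_i$ for some $i\ge2$. The functions $W$ for the two signs have no common zero.

\medskip
\noindent{\sc Step 2: extension to the cut cylinder.} We claim that $g_\alpha$ is holomorphic on
\[
Z=\{\phi\in\C/2\pi\Z:\ \mu(\phi)\notin(-\infty,0]\}.
\]
This is a cylinder with four vertical cuts, which start at the four zeros of $\mu$, the {\em tips}.

Let $|\Im\vt(\phi,0)|<y$ be the largest strip in $Z$ on which $g_\alpha$ is holomorphic, and suppose $y<\tau(0)$. On the closed strip, $\vt(\phi,\la)=\vt(\phi,0)+O(\la)$. Shifting the contour to height $y'<y$ gives
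\[
|\Phi_l(\la)|\le C_{y'}e^{-|l|(y'-Cr)},\qquad|\la|\le r,
\]
with $C$ independent of $y'$. By \eqref{e:zeros}, $\Phi_l$ has at least $c_1\sqrt r\,|l|$ zeros in $[r/8,r/2]$ for large $|l|$, with $c_1>0$ independent of $r$. Take $r$ small and then $y'$ close to $y$. By \eqref{e:Jensen}, $\Phi(\cdot,0)$ is holomorphic in a strip wider than $y$. This holds for both signs, so $g_\alpha$ is holomorphic there, a contradiction.

\medskip
\noindent{\sc Step 3: a difference equation.} Fix $\la^*\in(0,\la_0)$. A star will denote the value at $\la^*$, and $\la$ will lie in a small complex disc about $\la^*$. For $s$ near $[\delta^*/2,\pi-\delta^*/2]$ put $\mu^*=\mu(\ii\tau^*+s,\la^*)$ and
\[
\chi(s,\la)=\frac\pi2+\frac c{c^*}\int_{\pi/2}^s\sqrt{\frac{\mu^*-\la^*}{\mu^*-\la}}\;ds .
\]
Then $(\ii\tau+\chi,\la)$ and $(\ii\tau^*+s,\la^*)$ correspond to the same $\phi$. At the ends of the interval, $\chi$ equals $\delta/2$ and $\pi-\delta/2$. For real $\la$ and $s$ in the interval we have $\mu^*\le0$, so
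\[
\p_\la\log\p_s\chi=\frac{c'}c+\frac1{2(\mu^*-\la)}<0 .
\]
Thus $\p_\la\chi(s,\la^*)$ is strictly decreasing in $s$, and for non-real $\la$ the function $\Im\chi$ is monotone in $s$. Consequently
\begin{equation}\label{e:chi}
|\Im\chi|\le\tfrac12|\Im\delta|,\qquad
|\p_\la\chi(s,\la^*)|<\tfrac12\delta'(\la^*)\quad\mbox{for }\ \delta^*/2<s<\pi-\delta^*/2 .
\end{equation}

Modulo periods, $\mu$ takes values in $[-\infty,0]$ only on the arc $\ii\tau+\chi$. By Step 2, $\Phi$ is therefore holomorphic in $(\vt,\la)$ for $|\Im\vt|<\Re\tau-\frac12|\Im\delta|$. So for every $\eta>0$,
\[
|\Phi_l|\le C_\eta\exp\big(-|l|(\Re\tau-\tfrac12|\Im\delta|-\eta)\big).
\]

By \eqref{e:zeros}, $u_l=\Phi_l/(2\ii\sin\zeta_l)$ is holomorphic for large $|l|$. Outside the discs $|\zeta_l-\pi j|<1$, $j\in\Z$, we have $|\sin\zeta_l|\ge c_2e^{|l||\Im\delta|/2}$. These discs have size $O(1/|l|)$ in $\la$, and inside them we use the maximum principle. We get $|u_l|\le C_\eta e^{-|l|(\Re\tau-\eta)}$.

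Hence $u=\sum u_le^{\ii(l+\rho)\vt}$, summed over large $|l|$, is holomorphic for $|\Im\vt|<\Re\tau$. It satisfies
\begin{equation}\label{e:difference}
\Phi(\vt)=e^{-\ii\sigma/2}u(\vt+\delta/2)-e^{\ii\sigma/2}u(\vt-\delta/2)+\Phi^0(\vt),
\end{equation}
where $\Phi^0$ is a finite sum of exponentials.

\medskip
\noindent{\sc Step 4: crossing the cuts.} Let $\delta^*/2<s_0<\pi-\delta^*/2$. Near $(s_0,\la^*)$ the functions $z_\pm=\chi\pm\delta/2$ are holomorphic coordinates. The quotient
\[
\tilde W=W(\ii\tau+\chi,\la)/W(\ii\tau^*+s,\la^*)
\]
is holomorphic and non-zero there, also when $s_0=\pi/2$. The function
\[
U_\pm(s,\la)=e^{\mp\ii\sigma/2}u(\ii\tau+z_\pm,\la)/\tilde W
\]
is holomorphic where $\Im z_\pm<0$. Where both are defined, \eqref{e:difference} gives
\[
U_+-U_-+\Phi^0/\tilde W=g_\alpha(\phi)\,W(\ii\tau^*+s,\la^*),
\]
and the right side does not depend on $\la$. So $\p_\la U_+$ extends holomorphically to $\{\Im z_+<0\}\cup\{\Im z_-<0\}$.

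By Hartogs' argument it extends to a full neighborhood of $(s_0,\la^*)$. Indeed, center $z_\pm$ at that point and write $z_\pm=w\pm\xi-\ii\xi^2$. For small $r$, the circle $|\xi|=r$ lies in the union when $\Im w<r^2$, and the whole disc does when $\Im w<0$. Cauchy's formula in $\xi$ gives the extension.

By \eqref{e:chi}, $\p_\la z_+\ne0$. So there is $\la'$ arbitrarily close to $\la^*$ with $\Im z_+(s_0,\la')<0$. Integrating $\p_\la U_+$ from $\la'$ extends $U_+$ to a full neighborhood. The same holds for $U_-$.

We conclude that $\Phi(\cdot,\la^*)$ extends across $\ii\tau^*+s_0$, and that $u$ extends, jointly in $(\vt,\la)$, across $\ii\tau^*+s_0\pm\delta^*/2$. The same argument applies after a shift by $\pi$ and on the lower edge of the strip. Taking $s_0=3\delta^*/2$ and $s_0=\pi-3\delta^*/2$, we see in particular that $u$ is holomorphic at $\ii\tau\pm\delta$.

\medskip
\noindent{\sc Step 5: the tips.} Let $\la$ be real and near $\la^*$, and let $z$ be small with $\Im z<0$. Apply \eqref{e:difference} at the two points $\vt_\pm=\ii\tau+z\pm\delta/2$. The terms $u(\ii\tau+z)$ cancel in the combination
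\[
e^{-\ii\sigma/2}\Phi(\vt_+)+e^{\ii\sigma/2}\Phi(\vt_-).
\]
By Step 4, this combination is holomorphic at $z=0$, jointly in $(z,\la)$.

Both points $\vt_\pm$ lie over a neighborhood of the same tip, where $\mu$ is a local coordinate. If $\vt_-$ has coordinate $\mu$, then $\vt_+$ has coordinate $\iota_\la(\mu)$, defined by $\int_0^\mu ds/\sqrt P+\int_0^{\iota_\la}ds/\sqrt P=0$. Hence
\[
\iota_\la(\mu)=-\mu-\tfrac12(\la^{-1}+a_0^{-1}+a_1^{-1})\mu^2+O(\mu^3).
\]
Since $Y(\mu)$ is even about $\ii\tau$, we also have $\int_{\vt_-}^{\vt_+}Y\,d\vt=\sigma+O(z^2)$. Put $F=g_\alpha\prod(\mu-a_i)^{\alpha_i/2}$, which does not depend on $\la$. We obtain, on a half-disc,
\begin{equation}\label{e:tip}
F(\mu)+M(\mu,\la)\,F(\iota_\la(\mu))=\mbox{holomorphic near }\mu=0,
\end{equation}
where $M=1+O(\mu^2)$ is holomorphic.

Differentiate \eqref{e:tip} in $\la$. The function $\p_\la\iota_\la$ vanishes to order exactly two at $\mu=0$, and $\p_\la M=O(\mu^2)$. So $\mu^2(F'+qF)$ is holomorphic at $0$ for some holomorphic $q$. On the cut disc we therefore have
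\[
F=e^{-\int_0^\mu q}\,(C_1/\mu+C_2\log\mu)+\mbox{holomorphic}.
\]
The coefficient of the logarithm in \eqref{e:tip} is $C_2(2+O(\mu))$, so $C_2=0$. Thus $g_\alpha$ has at most a simple pole at this tip, and likewise at the other three.

By Step 4, $g_\alpha$ continues across each open cut from either side. The two continuations agree near the tip, hence along the whole cut. So $\mu g_\alpha$ is holomorphic on $\C/2\pi\Z$.

The ends of the cylinder correspond to $s_0=\pi/2$, where $e^{\pm\ii\phi}$ is a local coordinate, $\Phi$ is holomorphic, and $W$ has a pole of order $m$. Hence $\mu g_\alpha=O(e^{(2-m)|\Im\phi|})$, which proves the lemma. \finishproof

\section{Definiteness of the frequency map}\label{sec:frequencies}

\begin{Prop}\label{Prop:convex}
For all parameters \eqref{e:kappa}, the matrix $\p^2S/\p I^2=-\p\om/\p I$ is positive definite.
\end{Prop}
{\em Proof.} Freeze $\om$ at the point considered and put $\Psi(\ka)=S+\om\cdot I$. This point is critical for $\Psi$, so the Hessian of $\Psi$ in $\ka$ is congruent to $\p^2S/\p I^2$. Write $\p_j=\p/\p\ka_j$. For $j\ne m$,
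\[
2(\ka_m-\ka_j)\,\p_j\p_m\sqrt R=(\p_j-\p_m)\sqrt R ,
\]
and $\Psi$ satisfies the same equation. So its Hessian is diagonal, and it remains to show that $\p_j^2\Psi>0$.

Continue $\sqrt R$ to the upper half-plane. On the real axis it is positive on $(-\infty,\la)$ and on the bands, and imaginary elsewhere. Since $\p_m\sqrt R=O(|s|^{-3/2})$, Cauchy's theorem gives
\begin{equation}\label{e:Cauchy}
\p_m\Big(S+\pi\sum_iI_i\Big)=-\int_{-\infty}^0\p_m\sqrt R\,ds .
\end{equation}
Choose constants $c_m$ such that ${\mathcal D}=-4\p_j^2+2\sum c_m\p_m$ annihilates all the $I_i$ at our point. Then ${\mathcal D}\sqrt R=f\sqrt R$, where $f=(\ka_j-s)^{-2}+\sum c_m(\ka_m-s)^{-1}$. By \eqref{e:Cauchy},
\begin{equation}\label{e:sign}
-4\p_j^2\Psi={\mathcal D}\Psi={\mathcal D}S=-\int_{-\infty}^0f\sqrt R\,ds .
\end{equation}
The numerator of $f$ has degree at most $d$. It changes sign in every band that does not end at $\ka_j$.

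If $j=1$, this accounts for all its zeros. So $f>0$ on $(-\infty,\la)$, and \eqref{e:sign} gives the claim.

If $j\ge2$, then ${\mathcal D}S=\int_0^\la f\sqrt R\,ds$, so $\int_{-\infty}^\la f\sqrt R\,ds=0$. The remaining zero $s_0$ therefore lies in $(-\infty,\la)$. Move to the left from $\ka_j$, where $f>0$. Each subsequent band brings one pole and one zero, and then comes the pole $\la$. Hence $f<0$ on $(s_0,\la)$ and $f>0$ on $(-\infty,s_0)$. It follows that $\int_{-\infty}^uf\sqrt R\,ds>0$ for every $u<\la$. Take $u=0$ in \eqref{e:sign}. \finishproof

\section{Proof of Theorem \ref{Th:Laplace} and Theorem \ref{Th:length}}\label{sec:proofs}

\subsection{Reduction to an estimate}

Let $\Omega$ be convex with positive curvature, and let $\sfs_\Omega(p)=\max_{x\in\Omega}p\cdot x$ be its support function. Define $g_\Omega\in C^\infty(\Gamma)$ by
\[
\sfs_\Omega(\nu)=\sfs_E(\nu)+|A^{-1}x|\,g_\Omega(x),\qquad\nu=A^{-1}x/|A^{-1}x| .
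\]

\begin{Prop}\label{Prop:local}
Let $\Omega_t$ be a continuous family of convex domains with positive curvature, satisfying the hypothesis of Theorem \ref{Th:Laplace} or of Theorem \ref{Th:length}. Suppose $g_{\Omega_{t_0}}=0$ on $D$. Then for all $t$ near $t_0$, some congruent copy $\Omega$ of $\Omega_t$ has $g_\Omega=0$ on $D$.
\end{Prop}

\noindent{\em Proof of Theorems \ref{Th:Laplace} and \ref{Th:length}.} The set of $t$ for which $\Omega_t$ is congruent to $E$ is closed. Around any of its points take an interval on which the curvature is positive.

Fix $D$. The set of $t$ in this interval for which some copy of $\Omega_t$ has $g=0$ on $D$ is non-empty and closed. It is open by Proposition \ref{Prop:local}, so it is the whole interval. Now let $D$ exhaust a dense subset of $\Gamma$, and take a convergent subsequence of the corresponding motions. This shows that $\Omega_t$ is congruent to $E$ throughout the interval. The theorems follow by connectedness. \finishproof

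\noindent{\em Proof of Proposition \ref{Prop:local}.} The differential at the identity of the map sending a motion $\mathsf R$ to $g_{\mathsf R\Omega_{t_0}}|_D$ is an isomorphism onto $\cN|_D$. By the implicit function theorem we may move $\Omega_t$, continuously in $t$, so that $g_t:=g_{\Omega_t}$ is orthogonal to $\cN$ in $L^2(D)$.

Suppose that $g_t|_D\ne0$ for some $t$ arbitrarily close to $t_0$, say with $t>t_0$. Then there is a sequence $t_j\to t_0$ with
\[
0<\ep=\ep_j:=\|g_{t_j}\|_{C(D)}=\max_{t_0\le t\le t_j}\|g_t\|_{C(D)}\to0 .
\]
We write $F=O(\ep^{a-})$ if every $C^m$ norm of $F$ is at most $C_{m,\eta}\,\ep^{a-\eta}$ for every $\eta>0$, uniformly in $j$ and in $t\in[t_0,t_j]$. For functions bounded in $C^\infty$ on a product of circles and intervals, the interpolation inequalities show that it suffices to check this for $m=0$. In particular $g_t=O(\ep^{1-})$ on $D$.

\begin{Lemma}\label{Lem:key}
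For $\ka$ in a compact subset of $\cP$ and all resonant pairs $(k,\ka)$, one has $|\cR_kg_{t_j}(\ka)|\le C\ep^{31/30}$.
\end{Lemma}

Assume the lemma. The coefficients $\cR_kg_{t_j}$ also decay rapidly in $k$, uniformly in $j$. So $\sum|k|^{2s}m_k(g_{t_j})^2\le C\ep^2$. By Proposition \ref{Prop:estimate}, $\tilde g_{t_j}/\ep$ is bounded in $H^s$.

A subsequence of $g_{t_j}/\ep$ therefore converges uniformly on $D$ to a function $g$ of norm one, orthogonal to $\cN$. By the lemma, all resonant coefficients of $g$ vanish. This contradicts Theorem \ref{Th:Radon}. \finishproof

It remains to prove Lemma \ref{Lem:key}.

\subsection{The generating function}

Describe an oriented line by its direction $v\in S^d$ and the covector $-x\cdot dv$, where $x$ is any of its points. Suppose $v$ is reflected into $v'$ at $x\in\p\Omega$. Then $\sfs_\Omega(v-v')=x\cdot(v-v')$, and its differential is $x\cdot dv-x\cdot dv'$. So $\sfs_\Omega(v-v')$ generates the billiard map. Its sum over a periodic orbit is the length of the orbit.

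It suffices to prove the lemma on a small closed box $\cB\subset\cP$, which we regard as a set of actions. For $t$ near $t_0$, the function $g_t$ is $C^2$-small in a neighborhood of $D$. So near $\T^d\times\cB$ the billiard map of $\Omega_t$ has the form
\[
(\te+\p_\eta S_t(\te,\eta),\,\eta)\longmapsto(\te,\,\eta+\p_\te S_t(\te,\eta)),\qquad S_t=S(\eta)+V_t(\te,\eta).
\]
Here $V_t$ is periodic in $\te$, bounded in $C^\infty$, and continuous in $t$. Let $\te'$ be the initial angle. We normalize $S_t$ so that $(\te-\te')\cdot\eta+S_t$ and $\sfs_{\Omega_t}(v-v')$ differ by the coboundary of a fixed function. A constant in $S$, independent of $t$, plays no role and is omitted.

We claim that, on $\T^d\times\cB$,
\begin{equation}\label{e:V}
V_t=2J(\eta)\,g_t(x(\te,\eta))+O(\ep^{2-}),\qquad V_{t_0}=0 .
\end{equation}
Join $\sfs_E$ to $\sfs_{\Omega_t}$ by a segment. Along the segment, the derivatives of the two generating functions agree at corresponding points of the graph. Their common value is $|v-v'|\,|A^{-1}x|\,g_t(x)$, where $x\in\Gamma$ has normal parallel to $v-v'$. At the unperturbed point of the graph this equals $2Jg_t$.

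For $\eta\in\cB$ the unperturbed point lies over $D$. So it satisfies the equations of the perturbed point up to $O(\ep^{1-})$, and the two points are $O(\ep^{1-})$ apart. This proves \eqref{e:V}.

Let $V_{t,k}(\eta)$ be the Fourier coefficients of $V_t$ in $\te$. By \eqref{e:V}, Lemma \ref{Lem:key} follows once we show, uniformly in $k$, that
\begin{equation}\label{e:goal}
V_{t_j,k}(I_*)=O(\ep^{21/20-})\qquad\mbox{if }I_*\in\cB\mbox{ and }k\cdot\om(I_*)\in2\pi\Z .
\end{equation}

\subsection{The Laplace spectrum}

Assume (H). Choose $h\asymp\ep^3$ such that $h^{-2}$ is at distance at least $h^{2N}$ from all the spectra.

Fix $0<\beta\le1/10$ and put $\gamma=\ep^\beta$. Consider the points $I^\circ\in\cB$ at distance at least $\gamma$ from $\p\cB$ whose frequency $\om^\circ$ satisfies
\[
{\rm dist}(k\cdot\om^\circ,2\pi\Z)\ge\gamma|k|^{-d-1},\qquad k\ne0 .
\]
In a ball of frequencies of radius $r\le1$, this condition excludes measure $O(\gamma r^{d-1})$. By Proposition \ref{Prop:convex}, $\om$ is a local diffeomorphism, so the points $I^\circ$ are $C\gamma$-dense in $\cB$. Call $I$ {\em admissible} if it is within $Ch$ of such a point and belongs to $h(\Z^d+\mathfrak m)$, with $\mathfrak m$ from Proposition \ref{Prop:monodromy}. Admissible points are also $C\gamma$-dense.

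Fix an admissible $I$, and let $\langle\cdot\rangle$ be the mean over $\T^d$. If $e=O(\ep^{a-})$, then the equation
\begin{equation}\label{e:homological}
v-v(\cdot-\om^\circ)=e-\langle e\rangle
\end{equation}
has a unique solution of mean zero, and $v=O(\ep^{a-\beta-})$.

\medskip
\noindent{\sc Step 1: an almost invariant torus.} For a small periodic function $\psi$ let
\[
{\mathcal C}[\psi](\te)=\mathop{\rm crit}_{\te',\eta}\big[(\te-\te')\cdot(\eta-I)+S_t(\te,\eta)+\psi(\te')\big].
\]
If $\psi=O(\ep^{1-\beta-})$, the critical point has $\eta\in\cB$ and $\te'=\te-\om^\circ+O(\ep^{1-\beta-})$. The differential of ${\mathcal C}$ at $\psi$ is $v\mapsto v(\te')$.

Start from $\psi=0$ and $\cH=S(I)$. The error $e={\mathcal C}[\psi]-\psi-\cH$ is then $V_t(\cdot,I)=O(\ep^{1-})$. Replace $(\psi,\cH)$ by $(\psi+v,\cH+\langle e\rangle)$, with $v$ from \eqref{e:homological}. This improves the error by a factor $\ep^{1-2\beta-}$. After finitely many steps we have $\psi_t=O(\ep^{1-\beta-})$ and a constant $\cH_t$, both continuous in $t$, with
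\begin{equation}\label{e:torus}
{\mathcal C}[\psi_t]=\psi_t+\cH_t+O(\ep^{4-}),\qquad\cH_{t_0}=S(I).
\end{equation}

\medskip
\noindent{\sc Step 2: a quasi-mode.} Let $M_t$ and $\varsigma$ be as in Proposition \ref{Prop:monodromy}. For periodic $b$ put
\[
w_b=e^{\ii(I\cdot\te+\psi_t)/h}\,b,\qquad
{\mathcal M}b=e^{-\ii\varsigma-\ii(I\cdot\te+\psi_t+\cH_t)/h}\,M_tw_b .
\]
By stationary phase, \eqref{e:torus}, and the form of the principal symbol,
\[
{\mathcal M}b=b(\cdot-\om^\circ)+{\mathcal E}b,
\]
where ${\mathcal E}$ maps $O(\ep^{a-})$ to $O(\ep^{a+1-\beta-})$.

Start from $b=1$ and $z=1$. Given $e={\mathcal M}b-zb$, replace $(b,z)$ by $(b+v,z+\langle e\rangle)$, with $v$ from \eqref{e:homological}. The new error is
\[
{\mathcal E}v+(1-z)v+\langle e\rangle(1-b-v),
\]
which again gains a factor $\ep^{1-2\beta-}$. Thus for any $L$ we find $b=1+o(1)$ and $z_t=1+o(1)$, continuous in $t$, such that
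\[
M_tw_b=z_t\,e^{\ii\varsigma+\ii\cH_t/h}\,w_b+O(h^L).
\]

Take $L>2N+5$. By Proposition \ref{Prop:monodromy} and the choice of $h$, the factor $z_te^{\ii\varsigma+\ii\cH_t/h}$ is not a positive number for any $t\in[t_0,t_j]$. Its argument is continuous in $t$, so it varies by less than $2\pi$. Hence
\begin{equation}\label{e:invariant}
\cH_{t_j}-S(I)=O(h)=O(\ep^3).
\end{equation}

\medskip
\noindent{\sc Step 3: the second variation.} Take $t=t_j$ and drop it from the notation. Put $Q=S''(I)$, $\om=\om(I)$ and $p=\nabla\psi(\cdot-\om)$. Expanding the critical value in \eqref{e:torus} to second order and using \eqref{e:invariant}, we get
\begin{equation}\label{e:second}
\psi-\psi(\cdot-\om)=V(\cdot,I)+\tfrac12Qp\cdot p+\p_\eta V(\cdot,I)\cdot p+O(\ep^{3-3\beta-}).
\end{equation}

The mean of \eqref{e:second} gives $\langle V\rangle(I)=O(\ep^{2-2\beta-})$ on a $C\gamma$-dense set. Now a function $F$ on a box which is bounded by $\eta$ on a $C\gamma$-dense set satisfies
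\[
\sup|F|\le C_m(\eta+\gamma^m\|F\|_{C^m}).
\]
This follows from $\sup|F|\le\eta+C\gamma\sup|\nabla F|$ and the interpolation inequality for $\nabla F$. Since $m$ and $\beta$ are arbitrary,
\begin{equation}\label{e:mean}
\langle V\rangle=O(\ep^{2-})\quad\mbox{on }\cB .
\end{equation}
This is \eqref{e:goal} for $k=0$.

Now fix $\beta=1/10$ and take the mean of \eqref{e:second} again. By Proposition \ref{Prop:convex} and \eqref{e:mean},
\[
c\,\|\nabla\psi\|_{L^2}^2\le O(\ep^{2-})+O(\ep^{1-})\,\|\nabla\psi\|_{L^2}.
\]
Thus $\|\nabla\psi\|_{L^2}=O(\ep^{1-})$, with no loss from small divisors.

Let $I_*$ be resonant for $k\ne0$, and choose an admissible $I$ within $C\gamma$ of it. Then $|1-e^{-\ii k\cdot\om}|\le C\gamma|k|$. The $k$-th Fourier coefficient of \eqref{e:second} gives
\[
|V_k(I)|\le C\gamma\|\nabla\psi\|_{L^2}+O(\ep^{2-2\beta-})=O(\ep^{11/10-}).
\]
Finally $V_k(I_*)-V_k(I)=O(\gamma\ep^{1-})$. This proves \eqref{e:goal} under (H). \finishproof

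\subsection{The length spectrum}

Assume that $\bigcup_t{\mathcal L}_t$ has empty interior, and put $\gamma=\ep^{1/20}$. For $|k|>1/\gamma$, \eqref{e:goal} follows from the rapid decay of Fourier coefficients. Let $|k|\le1/\gamma$.

Round the components of $\om(I_*)/2\pi$ to multiples of $1/\lceil1/\gamma\rceil$. If $k\ne0$, readjust the component with largest $|k_i|$ so as to restore the value of $k\cdot\om$. By Proposition \ref{Prop:convex} we obtain $I$ with $|I-I_*|\le C\gamma$ whose frequency $\om$ satisfies
\[
k\cdot\om\in2\pi\Z,\qquad q\,\om\in2\pi\Z^d\quad\mbox{for some }1\le q\le C\gamma^{-2}.
\]
By Taylor's formula, $V_t=O(\ep^{1-})$ and $V_{t_0}=O(\ep^{2-})$ also hold within distance $C\gamma$ of $\cB$.

Periodic orbits of $\Omega_t$ near this torus are critical points of
\[
\sum_{i=0}^{q-1}\big[(\te_{i+1}-\te_i)\cdot\eta_i+S_t(\te_{i+1},\eta_i)\big],\qquad\te_q=\te_0+q\om ,
\]
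and the critical values are their lengths. Write $\te_i=\te_0+i\om+u_i$ and $\eta_i=I+p_i$, with $u_0=u_q=0$. The unperturbed quadratic part in $(u,p)$ is
\[
\sum_i\big[(u_{i+1}-u_i)\cdot p_i+\tfrac12S''(I)p_i\cdot p_i\big].
\]
By Proposition \ref{Prop:convex}, its inverse has norm $O(q^2)$.

Since $q^5\le C\ep^{-1/2}$, for each $\te_0$ there is a unique critical point in $(u,p)$ of size $O(q^3\ep^{1-})$. The corresponding value is
\[
L_t(\te_0)=\mbox{const}+\sum_{i=1}^qV_t(\te_0+i\om,I)+O(q^3\ep^{2-}),
\]
with a constant independent of $t$. The maximum and the minimum of $L_t$ are lengths of periodic trajectories, and they are continuous in $t$. So they do not depend on $t$.

Comparing $t_j$ with $t_0$ gives $\sum_iV_{t_j}(\te_0+i\om,I)=O(q^3\ep^{2-})$. The $k$-th Fourier coefficient of this sum is $qV_{t_j,k}(I)$. Passing from $I$ to $I_*$ costs $O(\gamma\ep^{1-})$, and \eqref{e:goal} follows. This completes the proof of Lemma \ref{Lem:key}. \finishproof

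\section{Appendix: The monodromy operator}

We use the standard calculus of semiclassical Fourier integral operators associated with canonical graphs \cite{GS}. Operator identities are microlocal, near the lines in $\T^d\times\cB$, and modulo $O(h^\infty)$. All estimates are uniform for $t$ near $t_0$.

\begin{Prop}\label{Prop:monodromy}
There are $\mathfrak m\in\R^d$, $\varsigma\in\R$ and operators
\[
M_tw(\te)=(2\pi h)^{-d}\iint e^{\frac\ii h((\te-\te')\cdot\eta+S_t(\te,\eta))}a_t(\te,\eta;h)\,w(\te')\,d\te'd\eta ,
\]
acting on $e^{\ii\mathfrak m\cdot\te}C^\infty(\T^d)$, with the following properties.
\begin{itemize}
\item[(a)] The symbol $a_t$ is classical, periodic in $\te$, compactly supported in $\eta$, and continuous in $t$. Near $\T^d\times\cB$ its principal part is $e^{\ii\varsigma}|\det(1+\p_\te\p_\eta S_t)|^{1/2}$.
\item[(b)] Let $w$ be microlocalized in $\T^d\times\cB$ with $\|w\|\asymp1$. If $\|M_tw-zw\|=O(h^L)$ for some bounded $z>0$, then ${\rm dist}(h^{-2},{\rm Spec}\,\Delta_t)=O(h^{L-5})$.
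\end{itemize}
\end{Prop}
{\em Proof.} For $f\in L^2(S^d)$ the function
\[
u_f(x)=(2\pi h)^{-d/2}\int_{S^d}e^{\ii x\cdot v/h}f(v)\,dv
\]
solves the Helmholtz equation with eigenvalue $h^{-2}$ in $\R^n$. Let $F^0f$ and $F^1f$ be the restrictions of $u_f$ and $h(\p_\nu-K_t)u_f$ to $\p\Omega_t$. In the Dirichlet case take $K_t=0$.

Our lines cross $\p\Omega_t$ transversally at two points. Splitting the kernel by the sign of $\nu\cdot v$ gives $F^j=F^j_++F^j_-$. These are elliptic Fourier integral operators with phase $x\cdot v$, associated with the maps from a line to its exit and entry data. The symbol of $(F^0_\pm)^*F^0_\pm$ is $|\nu\cdot v|^{-1}$, and $F^1_\pm$ has the extra factor $\ii\nu\cdot v$.

Put $j=0$ in the Dirichlet case and $j=1$ otherwise, and define
\[
M=-(F^j_-)^{-1}F^j_+,\qquad\mbox{so that}\qquad F^jf=F^j_-(f-Mf).
\]
The operator $M$ quantizes the billiard map. Its phase is the critical value $\sfs_{\Omega_t}(v-v')$ of $x\cdot(v-v')$ on $\p\Omega_t$. Since $|\nu\cdot v|=|\nu\cdot v'|$ at a reflection, $M$ is unitary to leading order. Its principal symbol has locally constant argument with respect to the flat structure of the Maslov bundle.

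The action-angle chart is exact symplectic. As in \cite{CdV}, it is quantized by a Fourier integral operator $T$, unitary to leading order, whose principal symbol is a flat section of the Maslov bundle. This operator acts on $e^{\ii\mathfrak m\cdot\te}C^\infty(\T^d)$, where $\mathfrak m$ represents the Maslov class. Then $M_t=T^{-1}MT$ has the stated form and satisfies (a).

To prove (b), put $f=Tw$. Green's formula gives $(F^0)^*F^1=(F^1)^*F^0$. The graphs of the billiard map, of its inverse, and of the identity are disjoint on our set of lines. So this identity splits, and in particular
\[
(F^0_-)^*F^1_+=(F^1_-)^*F^0_+,\qquad Z_+=-Z_-,
\]
where $Z_\pm=\frac1{2\ii}\big((F^0_\pm)^*F^1_\pm-(F^1_\pm)^*F^0_\pm\big)$ has principal symbol $\pm1$. Let $f'=Mf$. In the Dirichlet case $F^0_+f=-F^0_-f'$, and hence
\[
\langle Z_+f,f\rangle=-\Im\langle F^1_+f,F^0_-f'\rangle=-\Im\langle F^0_+f,F^1_-f'\rangle
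=\Im\langle F^0_-f',F^1_-f'\rangle=\langle Z_+f',f'\rangle .
\]
The Robin case is the same with the indices $0$ and $1$ interchanged.

Since $f'=zf+O(h^L)$ with $z>0$, we get $z=1+O(h^L)$. Therefore $\|F^jf\|=O(h^L)$. This boundary function is microlocalized in a compact set, so its $H^2$ norm is $O(h^{L-2})$. Subtracting from $u_f$ a function of $H^2(\Omega_t)$ norm $O(h^{L-3})$, we obtain $\tilde u$ in the domain of $\Delta_t$ with
\[
\|(\Delta_t-h^{-2})\tilde u\|=O(h^{L-5}).
\]

Finally, for $\chi\in C_0^\infty({\rm int}\,\Omega_t)$, the form $\int\chi^2|u_f|^2dx$ is given by a pseudodifferential operator on $S^d$ whose symbol at a line $\ell$ is $\int_\ell\chi^2$. Choosing $\chi$ so that this is positive on our lines gives $\|u_f\|_{L^2(\Omega_t)}\ge c>0$. The spectral theorem now yields (b). \finishproof

\end{document}
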